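\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CCu}{\mathbf{Cu}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Ct}{\mathrm{Cu}^{\mathrm{tw}}}
\newcommand{\cuntzle}{\preccurlyeq}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Limits of NCCW complexes with arbitrary $\K_1$-group]
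{Classification of inductive limits of 1-dimensional NCCW complexes with arbitrary $\K_1$-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Homomorphisms from any sequential inductive limit of 1-dimensional noncommutative CW complexes
into any C$^*$-algebra of stable rank one are classified up to approximate unitary equivalence.
This removes the hypothesis on $\K_1$ from a theorem of Robert. The invariant is a graded
ordered semigroup $\Ct$ whose part of degree zero is Robert's $\Cu^\sim$. It follows that the
inductive limits themselves, among them all A$\mathbb T$ algebras, are classified by $\Ct$.
It is also shown that $\Cu^\sim$ alone classifies the homomorphisms from such a limit $A$
exactly when $\K_1(A)=0$. As an application, the unitaries of a C$^*$-algebra of stable rank one
are classified up to approximate unitary equivalence.
\end{abstract}

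\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The subject of this paper is the classification of homomorphisms between C$^*$-algebras that
need not be simple. In \cite{robert}, Robert proved that the functor $\Cu^\sim$ classifies the
homomorphisms from inductive limits of 1-dimensional noncommutative CW (NCCW) complexes with
trivial $\K_1$-group into C$^*$-algebras of stable rank one. He suggested that some enlargement
of $\Cu^\sim$ might handle all 1-dimensional NCCW complexes and their limits. We construct such
an enlargement, which we call the twisted Cuntz semigroup and denote by $\Ct$.

For $A$ of stable rank one, $\Ct(A)$ is an ordered semigroup in the category $\CCu$. It is graded
by the free abelian group $\Lambda(A)$ on the set of unitaries in $1+A$. Its part of degree zero
is $\Cu^\sim(A)$, and its group of invertible elements fits into an exact sequence
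\begin{equation}\label{exact}
0\to \K_0(A)\to \Ct(A)^\times\xrightarrow{\ \deg\ }\Lambda(A)\to \K_1(A)\to 0.
\end{equation}
A morphism $\alpha\colon \Ct(A)\to\Ct(B)$ can be translated by a group homomorphism
$\theta\colon\Lambda(A)\to\Ct(B)^\times$, giving the morphism $\alpha+\theta\circ\deg$. On
invertible elements this is a change by a chain homotopy. We write $\alpha\approx\beta$ if $\beta$
can be approximated by translates of $\alpha$. The precise definitions are in Section \ref{functor}.
Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be stably isomorphic to a sequential inductive limit of 1-dimensional \emph{NCCW}
complexes, and let $s_A\in A^+$ be strictly positive. Let $B$ be a C$^*$-algebra of stable rank one.

(i) If $\alpha\colon\Ct(A)\to\Ct(B)$ is a morphism in $\CCu$ and $\alpha([s_A])\leq [b]$ for some
$b\in B^+$, then there is a homomorphism $\phi\colon A\to B$ with $\Ct(\phi)\approx\alpha$.

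(ii) Two homomorphisms $\phi,\psi\colon A\to B$ are approximately unitarily equivalent if and only
if $\Ct(\phi)\approx\Ct(\psi)$.
\end{theorem}

We also determine when the enlargement is needed.

\begin{theorem}\label{sharp}
Let $A$ be as in Theorem \ref{main}. The functor $\Cu^\sim$ classifies the homomorphisms from $A$
into C$^*$-algebras of stable rank one if and only if $\K_1(A)=0$.
\end{theorem}

In contrast with \cite{robert}, the condition in Theorem \ref{sharp} is on $A$ itself, and the
building blocks are unrestricted.

Robert's theorem grew out of the work of Ciuperca and Elliott \cite{ciuperca-elliott}, Robert and
Santiago \cite{robert-santiago}, and Ciuperca, Elliott, and Santiago \cite{ces} on intervals and
trees. The problem of going beyond trivial $\K_1$, already for circle algebras, is discussed in
\cite{gardella-perera} and \cite{cantier-unitaries}. Versions of the Cuntz semigroup that contain
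$\K_1$ have been introduced by Antoine, Dadarlat, Perera, and Santiago \cite{adps}, by Cantier
\cite{cantier-Cu1,cantier-systematic}, and by An and Liu \cite{an-liu}. The classification theorems
with non-trivial $\K_1$ that are known to us all require more than stable rank one of the
codomain. For instance, they assume real rank zero \cite{elliott}, simplicity
\cite{nielsen-thomsen,cgstw}, or the ideal property \cite{gong-jiang-li}, along with further
regularity. Closest to our setting, Cantier \cite{cantier-unitaries} treats unitaries in AF algebras
and shows that $\Cu$ does not classify the unitaries of the Jiang-Su algebra, while An, Elliott,
and Liu \cite{an-elliott-liu} treat normal elements in certain simple algebras of real rank zero.

Theorem \ref{main} has the following consequences:
\begin{enumerate}
\item the pair $(\Ct(A),[s_A])$ is a complete isomorphism invariant for the algebras $A$ of the
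theorem, and in particular for all inductive limits of circle algebras and dimension drop algebras
(Corollary \ref{isomorphism});

\item the unitaries of a stable rank one C$^*$-algebra are classified by a spectral counting
function with values in $\Ct$ (Theorem \ref{unitaries});

\item in real rank zero and stable rank one, unitaries are classified by $\Cu^\sim$ and $\K_1$,
with no assumption of simplicity or comparison (Corollary \ref{rr0}).
\end{enumerate}
For embeddings into simple algebras with strict comparison, we show that the relation $\approx$
reduces to the agreement of K-theory, traces, and determinants (Theorem \ref{simplethm}).

Here is the idea of the proof. Given a finite set $X$ of unitaries, we adjoin to $A$ a logarithm of
each of them, in a separate matrix corner. The resulting algebra $A[X]$ has stable rank one and
contains $A$ as a hereditary subalgebra. The semigroup $\Ct(A)$ is assembled from the semigroups
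$\Cu^\sim(A[X])$. If $A$ is a 1-dimensional NCCW complex and $X$ has one unitary for each edge, then
$A[X]$ is a 1-dimensional NCCW complex with trivial $\K_1$-group, so Robert's theorem applies to it.
Adding characters of $A[X]$ that vanish on $A$ to a homomorphism translates its invariant without
changing its restriction to $A$. The key point is that translations account for all the ambiguity in
extending a homomorphism from $A$ to $A[X]$. To prove this we use a projection introduced by Manuilov
\cite{manuilov}. The device of removing K-theory by an extension is in the spirit of the geometric
resolutions of \cite{rosenberg-schochet}.

Section \ref{prelims} collects the results that we quote and some lemmas on stable rank one.
The functor $\Ct$ is constructed in Section \ref{functor}, and Theorem \ref{main} is proved in
Section \ref{proof}. Section \ref{special} contains Theorem \ref{sharp} and the results on
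unitaries. Section \ref{simple} deals with simple codomains.

\section{Preliminary results}\label{prelims}
\subsection{The functor $\Cu^\sim$}
We write $A^\sim$ for the algebra obtained by adjoining a new unit to $A$, and
$\pi\colon A^\sim\to\C$ for the quotient map. A homomorphism keeps its name when it is extended to
unitizations, matrices, or stabilizations.

The objects of $\CCu$ are the ordered abelian monoids in which increasing sequences have suprema,
every element is the supremum of a $\ll$-increasing sequence, and addition is compatible with suprema
and with $\ll$. Here $\ll$ is compact containment. The element $0$ need not be the least one.
Morphisms preserve $0$, addition, order, suprema of increasing sequences, and $\ll$. We write
$S^\times$ for the group of invertible elements of $S$. Adding such an element is an order
automorphism of $S$.

A \emph{test set} in $S$ is a finite set $\cP$ of pairs $(x',x)$ with $x'\ll x$. Let us say that two
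morphisms $\alpha,\beta\colon S\to T$ \emph{match on} $\cP$ if
\[
\alpha(x')\leq\beta(x)\quad\text{and}\quad\beta(x')\leq\alpha(x)\qquad\text{for all }(x',x)\in\cP.
\]

Let $A$ have stable rank one. The following facts are in \cite[Section 3.1]{robert}. If $A$ is unital,
$\Cu^\sim(A)$ consists of the formal differences $[a]-n[1]$ with $[a]$ in the Cuntz semigroup $\Cu(A)$.
In general,
\[
\Cu^\sim(A)=\{[a]-n[1]\in\Cu^\sim(A^\sim)\mid \operatorname{rank}\pi(a)=n\}.
\]
This is an object of $\CCu$ with positive cone $\Cu(A)$. The functor $\Cu^\sim$ preserves finite
direct sums and sequential inductive limits, and it is invariant under approximate unitary equivalence.
It turns the corner embeddings of $A$ in $\M_n(A)$ and $A\otimes\cK$ into isomorphisms, which we treat
as identifications.

An invertible element of $\Cu^\sim(A)$ is compact, since $0$ is. In stable rank one, compact Cuntz
classes are classes of projections \cite[Theorem 3.5]{brown-ciuperca}. Hence
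$\Cu^\sim(A)^\times=\K_0(A)$. The other elements have approximate inverses, as observed in
\cite[Section 4]{revised}.

\begin{lemma}\label{inverse}
If $x'\ll x$ in $\Cu^\sim(A)$, then there is $z\in\Cu^\sim(A)$ with $x'+z\leq 0\leq x+z$.
\end{lemma}
\begin{proof}
For a positive element $a$ of a C$^*$-algebra with unit $e$, and $t>0$, functional calculus gives
\begin{equation}\label{cut}
[(a-t)_+]+[(te-a)_+]\leq [e]\leq [a]+[(te-a)_+].
\end{equation}
Choose $a\in\M_k(A^\sim)^+$, with $\pi(a)$ of rank $n$, and $t>0$ below the non-zero eigenvalues of
$\pi(a)$, such that $x'\leq[(a-t)_+]-n[1]$ and $[a]-n[1]\leq x$. Take $z=[(t1_k-a)_+]-(k-n)[1]$.
\end{proof}

Stable rank one passes to ideals, quotients, hereditary subalgebras, stabilizations, and inductive
limits. An extension of two algebras of stable rank one has stable rank one if and only if its index
map vanishes \cite[Proposition 4]{lin-rordam}. If $A$ has stable rank one, every element of $\K_1(A)$
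is the class of a unitary in $1+A$ \cite[Section 10]{rieffel}.

\subsection{NCCW complexes and Robert's theorem}
A 1-dimensional NCCW complex is an algebra
\begin{equation}\label{nccw}
A=\{(e,f)\in E\oplus \mathrm C([0,1],F)\mid f(0)=\gamma_0(e),\ f(1)=\gamma_1(e)\},
\end{equation}
where $E$ and $F$ are finite dimensional and $\gamma_0,\gamma_1\colon E\to F$ are homomorphisms, not
necessarily unital. Its $\K_1$-group is the cokernel of $\K_0(\gamma_1)-\K_0(\gamma_0)$. We use
Robert's classification in the following form.

\begin{theorem}[{\cite[Theorems 1.0.1, 3.2.2 (i), and 3.3.1]{robert}}]\label{robert}
Let $C$ be a 1-dimensional NCCW complex with $\K_1(C)=0$.

(i) If $C$ and $D$ are unital and $D$ has stable rank one, then every morphism $\Cu(C)\to\Cu(D)$ in
$\CCu$ is induced by a homomorphism $C\to D\otimes\cK$.

(ii) For every finite $\cF\subseteq C$ and $\epsilon>0$ there is a test set in $\Cu^\sim(C)$ with the
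following property. If $\sigma,\sigma'\colon C\to D$ are homomorphisms, $D$ has stable rank one, and
$\Cu^\sim(\sigma)$ and $\Cu^\sim(\sigma')$ match on the test set, then some unitary $w\in D^\sim$
satisfies $\|w\sigma(c)w^*-\sigma'(c)\|<\epsilon$ for all $c\in\cF$.
\end{theorem}

\subsection{Hereditary subalgebras and ideals}
The first lemma is a variant of \cite[Proposition 2.3.1]{robert}.

\begin{lemma}\label{aue}
Let $A$ be a full hereditary subalgebra of $I$, let $\cF\subseteq I$ be finite, and let $\epsilon>0$.
There are a finite set $\cF'\subseteq A$ and $\delta>0$ with the following property. Let
$\sigma,\sigma'\colon I\to D$ be homomorphisms, with $D$ of stable rank one. Suppose that $D$ is a
hereditary subalgebra of a C$^*$-algebra containing a contraction $w$ such that
\[
\|w\sigma(a)w^*-\sigma'(a)\|<\delta\quad\text{and}\quad\|w^*\sigma'(a)w-\sigma(a)\|<\delta
\qquad\text{for all }a\in\cF'.
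\]
Then some unitary $v\in D^\sim$ satisfies $\|v\sigma(c)v^*-\sigma'(c)\|<\epsilon$ for all $c\in\cF$.
\end{lemma}
\begin{proof}
Since $A$ is full, $I$ has an approximate unit of contractions of the form
$e=\sum_{j=1}^m y_jy_j^*$ with $y_j\in IA$. Fix one with $\|ece-c\|<\epsilon/4$ for $c\in\cF$. Let
$\cF'$ consist of the elements $y_j^*y_k$ and $y_j^*cy_k$ with $c\in\cF$. Put
\[
z=\sum_{j=1}^m\sigma'(y_j)w\sigma(y_j)^*\in D.
\]
Expanding the products, we see that $\|z^*z-\sigma(e^2)\|$ and $\|z\sigma(c)z^*-\sigma'(ece)\|$ are at
most $\delta(\sum_j\|y_j\|)^2$. By stable rank one, there are unitaries $v\in D^\sim$ with $v|z|$
arbitrarily close to $z$. If $\delta$ is small enough, in terms of the $y_j$, $\cF$, and $\epsilon$
only, such a unitary satisfies $\|v\sigma(ece)v^*-\sigma'(ece)\|<\epsilon/2$ for $c\in\cF$.
\end{proof}

In particular, $\sigma$ is approximately unitarily equivalent to $w\sigma(\cdot)w^*$ whenever $w$ is a
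partial isometry in the multiplier algebra of $D$ with $w^*w\sigma=\sigma$.

\begin{lemma}\label{move}
Let $\rho\colon A\to D$ be a homomorphism, with $D$ of stable rank one. Let $s_A\in A^+$ be strictly
positive, and suppose that $[\rho(s_A)]\leq[b]$ with $b\in D^+$. Then $\rho$ is approximately unitarily
equivalent to a homomorphism with range in $\overline{bDb}$.
\end{lemma}
\begin{proof}
By \cite[Proposition 2.1.2]{robert}, there is $y\in D$ with $y^*y=\rho(s_A)$ and
$yy^*\in\overline{bDb}$. Let $y=v|y|$ be its polar decomposition in $D^{**}$. Then $v\rho(\cdot)v^*$ is a
homomorphism into $\overline{bDb}$. Apply Lemma \ref{aue} with $w=v\rho(s_A/\|s_A\|)^{1/n}$ and $n$ large.
\end{proof}

\begin{lemma}\label{embed}
Let $D$ have stable rank one.

(i) If $P$ is a multiplier projection and $PDP$ is full, then $\Cu^\sim(PDP)\to\Cu^\sim(D)$ is an
isomorphism.

(ii) If $I$ is an ideal of $D$, then $\Cu^\sim(I)\to\Cu^\sim(D)$ is an order embedding. Its image is the
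kernel of $\Cu^\sim(D)\to\Cu^\sim(D/I)$.
\end{lemma}
\begin{proof}
(i) Suppose first that $D$ is separable. By \cite[Lemma 2.5]{brown}, there is a multiplier isometry of
$D\otimes\cK$ with range projection $P\otimes1$. Conjugation by it is an isomorphism of $D\otimes\cK$
onto $PDP\otimes\cK$. Its composite with the inclusion is approximately inner by Lemma \ref{aue}, and the
claim follows. In general, an element of $\Cu^\sim(D)$, or an inequality between two elements, involves
only countably many elements of $D$. Every countable subset of $D$ lies in a separable subalgebra $D_0$
of stable rank one such that $PD_0\subseteq D_0$ and $PD_0P$ is full in $D_0$. So the separable case
suffices.

(ii) The image is identified in \cite[Proposition 3.1.6 (i)]{robert}. Let us show that an element
$[a]-n[1]$ of $\Cu^\sim(I)$ which is positive in $\Cu^\sim(D)$ is positive in $\Cu^\sim(I)$. The
hereditary subalgebra of $D^\sim\otimes\cK$ generated by $a$ contains a projection $p$ equivalent to
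$1_n$. Modulo $I\otimes\cK$, this projection lies under the support of $\pi(a)$, which is a scalar
projection of rank $n$. By stable finiteness of $D^\sim/I$, the two are equal modulo $I\otimes\cK$. So
$p\in I^\sim\otimes\cK$, and $[p]-n[1]$ is in the kernel of $\K_0(I)\to\K_0(D)$. This kernel is zero
because the index map vanishes. Therefore $0=[p]-n[1]\leq[a]-n[1]$ in $\Cu^\sim(I)$.

Now let $x,y\in\Cu^\sim(I)$ satisfy $x\leq y$ in $\Cu^\sim(D)$. Given $x'\ll x$ in $\Cu^\sim(I)$, choose
$z\in\Cu^\sim(I)$ as in Lemma \ref{inverse}. Then $y+z$ is positive in $\Cu^\sim(D)$, hence in
$\Cu^\sim(I)$. Thus $x'\leq x'+z+y\leq y$ in $\Cu^\sim(I)$. Passing to the supremum gives $x\leq y$.
\end{proof}

\section{The functor $\Ct$}\label{functor}
In this section $A$, $B$, and $D$ have stable rank one.

\subsection{Definition and properties of $\Ct$}
Let $\cU(A)$ be the set of unitaries in $1+A\subseteq A^\sim$, and let $\Lambda(A)$ be the free abelian
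group with basis $(\delta_u)_{u\in\cU(A)}$. For $u\in\cU(A)$, let $\omega_u\colon\mathrm C_0(0,1)\to A$
be the homomorphism that sends $e^{2\pi it}-1$ to $u-1$. Let $\ell_u\in A^{**}$ be the image of the
function $t$ under the normal extension of $\omega_u$. Then
\[
\ell_u\,\omega_u(f)=\omega_u(tf),\qquad \ell_u-\ell_u^2=\omega_u(t-t^2),\qquad e^{2\pi i\ell_u}-1=u-1.
\]

Let $X\subseteq\cU(A)$ be finite. Put $X_+=X\sqcup\{0\}$, and let $\M_{X_+}$ be the matrix algebra with
matrix units $e_{uv}$, for $u,v\in X_+$. Set $c_0=1$ and $c_u=u-1$ for $u\in X$. Define
\[
I_X=\overline{\operatorname{span}}\,\{c_uac_v^*\otimes e_{uv}\mid a\in A,\ u,v\in X_+\}.
\]
This is a hereditary subalgebra of $A\otimes\M_{X_+}$. It contains $A\otimes e_{00}$ as a full corner,
which we identify with $A$. Inside $(A^{**}\otimes\M_{X_+})\oplus\C^X$, let us put
\[
h_u=(\ell_u\otimes e_{uu},\delta_u)\quad(u\in X),\qquad A[X]=I_X+\sum_{u\in X}\C h_u.
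\]
The $h_u$ are orthogonal positive contractions, they multiply $I_X$ into itself, and $h_u-h_u^2\in I_X$.
So $A[X]$ is a C$^*$-algebra, and we have an extension
\begin{equation}\label{extension}
0\to I_X\to A[X]\xrightarrow{\ \chi\ }\C^X\to0.
\end{equation}
Since $\K_1(\C^X)=0$, the algebra $A[X]$ has stable rank one.

Let $\deg=\Cu^\sim(\chi)\colon\Cu^\sim(A[X])\to(\Z\cup\{\infty\})^X$. We define
\[
\Ct_X(A)=\{x\in\Cu^\sim(A[X])\mid\deg x\in\Z^X\}.
\]
The addition is that of $\Cu^\sim(A[X])$. We declare that $x\leq y$ in $\Ct_X(A)$ if $x\leq y$ in
$\Cu^\sim(A[X])$ \emph{and} $\deg x=\deg y$.

If $Y\subseteq X$, then $A[Y]$ is a full corner of the ideal $\chi^{-1}(\C^Y)$ of $A[X]$. By Lemma
\ref{embed}, this identifies $\Ct_Y(A)$, as an ordered semigroup, with the set of elements of $\Ct_X(A)$
whose degree is supported in $Y$. We may thus define
\[
\Ct(A)=\bigcup_{X\subseteq\cU(A)\text{ finite}}\Ct_X(A),\qquad\deg\colon\Ct(A)\to\Lambda(A).
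\]
For infinite $X$ too, $\Ct_X(A)$ denotes the set of elements whose degree is supported in $X$. Note that
$\Ct_\varnothing(A)=\Cu^\sim(A)$.

We need one more piece of notation. The quotient of $A[X]^\sim$ by $I_X$ is $\C^{X_+}$, where the
coordinate $0$ is given by $\pi$. For $a\in(A[X]^\sim\otimes\cK)^+$, let $r(a)=(r_u(a))_{u\in X_+}$ be the
vector of ranks of the image of $a$ in $\C^{X_+}\otimes\cK$. The elements of $\Ct_X(A)$ are the
differences $[a]-r_0(a)[1]$ with $r(a)$ finite, and the degree of such a difference is
$(r_u(a)-r_0(a))_{u\in X}$. If $h\in\M_m(A[X]^\sim)^+$ and $r(h)=r(a)$, then $h-y^*ay\in\M_m(I_X)$ for
some $y$. Taking $c=|h-y^*ay|$, we get
\begin{equation}\label{samerank}
[h]\leq[a]+[c]\quad\text{for some }c\in\M_m(I_X)^+.
\end{equation}

\begin{proposition}\label{basic}
(i) $\Ct(A)$ is an object of $\CCu$, and Lemma \ref{inverse} holds in it. For finite $X$, the inclusion
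$\Ct_X(A)\to\Cu^\sim(A[X])$ is a morphism in $\CCu$.

(ii) The fibres of $\deg$ are the connected components of the ordered set $\Ct(A)$. Every morphism
$\Ct(A)\to\Ct(B)$ induces a group homomorphism $\Lambda(A)\to\Lambda(B)$ on degrees.

(iii) The sequence \eqref{exact} is exact, where $\delta_u$ is mapped to $[u]\in\K_1(A)$.
\end{proposition}
\begin{proof}
(i) Each fibre of $\deg$ is closed under increasing suprema in $\Cu^\sim(A[X])$. If an increasing sequence
has a supremum of finite degree, then its terms eventually have that degree. So, within a fibre, suprema
and the relation $\ll$ are those of $\Cu^\sim(A[X])$, and the axioms follow. If $x'$ and $x$ have the same
degree, the element $z$ of Lemma \ref{inverse} necessarily has degree $-\deg x$.

(ii) The elements $[h_u]$ and $[1-h_u]-[1]$ have degrees $\delta_u$ and $-\delta_u$, so $\deg$ is onto. Let
$x=[a]-n[1]$ and $y=[h]-n[1]$ have the same degree. To connect them we may decrease $y$, and so assume that
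$h$ is a matrix over $A[X]^\sim$. With $c$ as in \eqref{samerank}, $x+[c]$ is an upper bound for $x$ and
$y$. This proves the first claim. The second follows, since morphisms are additive and map components into
components.

(iii) We have $\Ct_X(A)^\times=\K_0(A[X])$ and $\K_*(I_X)=\K_*(A)$. The exponential map of
\eqref{extension} sends $\delta_u$ to $[e^{2\pi ih_u}]=[u]$. Hence the six-term sequence reads
\begin{equation}\label{sixterm}
0\to\K_0(A)\to\K_0(A[X])\to\Z^X\to\K_1(A)\to\K_1(A[X])\to0.
\end{equation}
Now take the union over $X$, and recall that $\cU(A)$ maps onto $\K_1(A)$.
\end{proof}

Let $\phi\colon A\to B$ be a homomorphism. Let $X\subseteq\cU(A)$ and $Y\subseteq\cU(B)$ be finite sets with
$\phi(X)\subseteq Y$, and let $\phi$ fix the index $0$. The formulas
\[
\phi_X(a\otimes e_{uv})=(\phi(a)\otimes e_{\phi(u)\phi(v)})\otimes e_{uv},\qquad
\phi_X(h_u)=h_{\phi(u)}\otimes e_{uu}
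\]
define a homomorphism $\phi_X\colon A[X]\to B[Y]\otimes\M_{X_+}$ that extends $\phi$, because
$\phi^{**}(\ell_u)=\ell_{\phi(u)}$. The maps $\Cu^\sim(\phi_X)$ act on degrees by
$\delta_u\mapsto\delta_{\phi(u)}$, and they are compatible with enlarging $X$ and $Y$. They therefore
define a morphism
\[
\Ct(\phi)\colon\Ct(A)\to\Ct(B).
\]
For composable $\phi$ and $\psi$, the maps $(\psi_Y\otimes\mathrm{id})\circ\phi_X$ and $(\psi\phi)_X$ are
conjugate by the scalar isometry $e_u\mapsto e_{\phi(u)}\otimes e_u$. So $\Ct(\psi\phi)=\Ct(\psi)\Ct(\phi)$.

If $\phi$ is injective on $X$, then omitting the last tensor factor in the formulas for $\phi_X$ gives a
homomorphism $\phi^X\colon A[X]\to B[\phi(X)]$. The maps $\phi^X\otimes e_{00}$ and $\phi_X$ are conjugate by
the multiplier $\sum_{u\in X_+}P_{\phi(u)}\otimes e_{u0}$, where the $P_v$ are the diagonal multiplier
projections of $B[\phi(X)]$. So $\phi^X$ and $\phi_X$ induce the same map. In particular,
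$\Ct(\mathrm{id})=\mathrm{id}$, and $\Ct$ is a functor.

\subsection{The case of an NCCW complex}
Let $A$ be as in \eqref{nccw}, with $F=\bigoplus_{j=1}^l\M_{f_j}$. Choose a rank one projection $p_j$ in each
summand of $F$, and put
\[
u_j=1+\big(0,(e^{2\pi it}-1)p_j\big)\in\cU(A).
\]
We call $u_1,\dots,u_l$ the \emph{edge unitaries} of $A$.

\begin{lemma}\label{edges}
Let $X$ be the set of edge unitaries. Then $A[X]$ is a 1-dimensional NCCW complex with trivial
$\K_1$-group, and the classes of the elements of $X$ generate $\K_1(A)$.
\end{lemma}
\begin{proof}
The $(u_j,0)$ entry of $I_X$ is $\mathrm C_0((0,1),p_jF)$, and the $(u_j,u_k)$ entry is
$\mathrm C_0((0,1),p_jFp_k)$, which is zero for $j\neq k$. So $I_X$ is obtained from $A$ by adding a row and a
column to each $\M_{f_j}$, with the new entries vanishing at both endpoints. The element $h_{u_j}$ acts as the
function $t$ in the new diagonal entry. Thus $A[X]$ is the algebra \eqref{nccw} associated to $E\oplus\C^l$,
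$\bigoplus_j\M_{f_j+1}$, and the maps
\[
(e,\lambda)\mapsto\begin{pmatrix}\gamma_0(e)&0\\0&0\end{pmatrix},\qquad
(e,\lambda)\mapsto\begin{pmatrix}\gamma_1(e)&0\\0&\lambda\end{pmatrix}.
\]
The difference of the induced maps on $\K_0$ is already onto when restricted to $\K_0(\C^l)$. Hence
$\K_1(A[X])=0$. The last assertion follows from \eqref{sixterm}.
\end{proof}

\begin{remark}\label{functions}
By \cite[Theorem 3.1]{aps}, the Cuntz semigroup of a 1-dimensional NCCW complex is the semigroup of lower
semicontinuous rank functions that satisfy the boundary conditions. Let us apply this to $A[X]^\sim$, and say
that $E$ has $k$ summands. We find that $\Ct_X(A)$ consists of the triples $(n,f,d)$, where
$n\in(\Z\cup\{\infty\})^k$, $d\in\Z^l$, and $f\colon[0,1]\to(\Z\cup\{\infty\})^l$ is lower semicontinuous, such
that
\[
f(0)=\K_0(\gamma_0)n,\qquad f(1)=\K_0(\gamma_1)n+d.
\]
The degree is $d$, and each fibre is ordered pointwise. For $A=\mathrm C(\mathbb T)$, the elements of degree $d$
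are the lower semicontinuous functions $f\colon\R\to\Z\cup\{\infty\}$ with $f(t+1)=f(t)+d$.
\end{remark}

\subsection{Equivalence of morphisms}
Let $X\subseteq\cU(A)$ be any subset, and let $\alpha\colon\Ct_X(A)\to T$ be a morphism in $\CCu$. Given a
homomorphism $\theta$ from the free abelian group on $X$ to $T^\times$, put
\[
\alpha^\theta(x)=\alpha(x)+\theta(\deg x).
\]
This is again a morphism in $\CCu$, since comparable elements have the same degree. We call it a
\emph{translate} of $\alpha$. We say that $\alpha$ and $\beta$ are \emph{equivalent}, and write
$\alpha\approx\beta$, if for every test set $\cP$ some translate of $\alpha$ matches $\beta$ on $\cP$.

This relation is symmetric. It is also transitive, as one sees by interpolating $x'\ll x''\ll x$. It is
preserved by composition on the left with any morphism, and on the right with any morphism that induces a
homomorphism on degrees. By Proposition \ref{basic} (ii), the semigroups $\Ct(A)$ and the equivalence classes of
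morphisms thus form a category. Equivalent morphisms agree in degree zero.

The semigroup $\Ct(A)$ is large, so as to be functorial. The next lemma shows that one may always work with a
small part of it. For an NCCW complex, the part computed in Remark \ref{functions} is enough.

\begin{lemma}\label{retract}
Suppose that the classes of the elements of $X\subseteq\cU(A)$ generate $\K_1(A)$. Then some translate of the
identity is a retraction of $\Ct(A)$ onto $\Ct_X(A)$. Hence every morphism on $\Ct_X(A)$ extends to $\Ct(A)$, and
two morphisms on $\Ct(A)$ are equivalent if their restrictions to $\Ct_X(A)$ are.
\end{lemma}
\begin{proof}
By \eqref{exact}, for each $u\notin X$ there is an invertible element $\theta(\delta_u)$ such that
$\delta_u+\deg\theta(\delta_u)$ is supported in $X$. Put $\theta(\delta_u)=0$ for $u\in X$. Then
$\mathrm{id}^\theta$ is a retraction. The remaining claims follow by composing with it.
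\end{proof}

\begin{lemma}\label{permanence}
(i) Let $j_A\colon A\to A\otimes\cK$ be the corner embedding. There is a morphism $\kappa_A$ such that
$\kappa_A\Ct(j_A)=\mathrm{id}$ and $\Ct(j_A)\kappa_A\approx\mathrm{id}$.

(ii) Let $A=\varinjlim A_i$ be a sequential limit of algebras of stable rank one, with canonical maps $\iota_i$.
If $\alpha,\beta\colon\Ct(A)\to T$ satisfy $\alpha\Ct(\iota_i)\approx\beta\Ct(\iota_i)$ for all $i$, then
$\alpha\approx\beta$.
\end{lemma}
\begin{proof}
(i) For finite $X$, the map $(j_A)^X$ embeds $A[X]$ as a full corner of $(A\otimes\cK)[j_A(X)]$. By Lemma
\ref{embed} (i), $\Ct(j_A)$ is an isomorphism onto $\Ct_{j_A(\cU(A))}(A\otimes\cK)$. Now apply Lemma \ref{retract}.

(ii) The set $\bigcup_i\iota_i(\cU(A_i))$ generates $\K_1(A)$. By Lemma \ref{retract}, it suffices to consider a
test set $\cP$ in $\Ct_X(A)$, where $X$ is a finite subset of this union. For large $i$ we can choose compatible
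sets $X_i\subseteq\cU(A_i)$ that are mapped bijectively onto $X$. Then $A[X]=\varinjlim A_i[X_i]$. By continuity of
$\Cu^\sim$, if $i$ is large then for each $(x',x)\in\cP$ there are $y'\ll y$ in $\Cu^\sim(A_i[X_i])$ whose images
lie between $x'$ and $x$. The degrees of $y'$ and $y$ both correspond to that of $x$ under $\Z^{X_i}\cong\Z^X$.
Choose $\theta\colon\Z^{X_i}\to T^\times$ such that $(\alpha\Ct(\iota_i))^\theta$ matches $\beta\Ct(\iota_i)$ on the
pairs $(y',y)$. Regard $\theta$ as a map on $\Z^X$, and extend it by zero on the other basis elements. Then
$\alpha^\theta$ matches $\beta$ on $\cP$.
\end{proof}

\begin{lemma}\label{degrees}
Let $\alpha,\beta\colon\Ct_X(A)\to\Ct_Y(B)$ be morphisms, with $X$ and $Y$ finite. If they are equivalent as
morphisms into $\Cu^\sim(B[Y]^\sim)$, then they are equivalent.
\end{lemma}
\begin{proof}
Enlarge a given test set so that it contains a pair of degree $\delta_u$ for every $u\in X$. Choose
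$\theta\colon\Z^X\to\K_0(B[Y]^\sim)$ such that $\alpha^\theta$ matches $\beta$ on it. For a pair $(x',x)$ in the
test set, the rank vectors in $\Z^{Y_+}$ of $\alpha^\theta(x')$ and $\alpha^\theta(x)$ agree, and so do those of
$\beta(x')$ and $\beta(x)$. The two matching inequalities force all four to agree. Hence $\theta$ takes values in
$\K_0(B[Y])$, and the inequalities hold in $\Ct_Y(B)$.
\end{proof}

\subsection{Comparison of extensions}
We now show that the invariant of a homomorphism on $A[X]$ is determined, up to equivalence, by the restriction of
the homomorphism to $A$.

\begin{lemma}\label{difference}
Let $\sigma,\sigma'\colon A[X]\to D$ be homomorphisms that agree on $I_X$. There is a homomorphism
$\theta\colon\Z^X\to\K_0(D)$ such that
\[
\Cu^\sim(\sigma')(x)=\Cu^\sim(\sigma)(x)+\theta(\deg x)\qquad\text{for all }x\in\Ct_X(A).
\]
\end{lemma}
\begin{proof}
Call a positive contraction $a\in\M_k(A[X]^\sim)$ admissible if $a-a^2\in\M_k(I_X)$. For such $a$, put
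\[
b=\sigma(a),\qquad b'=\sigma'(a),\qquad g=\sigma\big((a-a^2)^{1/2}\big).
\]
Since $\sigma$ and $\sigma'$ agree on $I_X$, we have $g^2=b-b^2=b'-(b')^2$ and $bg=gb=b'g=gb'$. It follows that
\[
P=\begin{pmatrix}1_k-b&g\\ g&b'\end{pmatrix}\in\M_{2k}(D^\sim)
\]
is a projection; this is the projection of \cite{manuilov}. As $\pi(P)$ has rank $k$, the element
$\Theta(a)=[P]-k[1]$ belongs to $\K_0(D)$.

The function $\Theta$ is additive under direct sums, vanishes at $a=0$ and at $a=1$, and is constant along paths of
admissible elements. Two admissible elements of the same size and with the same rank vector are joined by such a
path. Indeed, conjugate one of them by a path of unitaries until both have the same image in $\M_k(\C^{X_+})$, and
then follow the line segment. So $\Theta(a)$ is an additive function of $r(a)$ that vanishes at $(1,\dots,1)$. Hence
there is a homomorphism $\theta\colon\Z^X\to\K_0(D)$ with
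\[
\Theta(a)=\theta\big(\deg([a]-r_0(a)[1])\big)\qquad\text{for all admissible }a.
\]

Let us show that $[b']=[b]+\Theta(a)$. Put $e=\operatorname{diag}(0,1_k)$ and $y=PeP$, and let $0<t<1$. For any $z$,
the elements $(z^*z-t)_+$ and $(zz^*-t)_+$ are Cuntz equivalent. Applying this to $eP$, and to $(1-e)P$ with $1-t$ in
place of $t$, we get
\[
[(y-t)_+]=[(b'-t)_+],\qquad[(tP-y)_+]=[(t1_k-b)_+].
\]
Denote the last class by $w$. By \eqref{cut}, applied to $y$ with unit $P$ and to $b$ with unit $1_k$,
\[
[(b'-t)_+]+w\leq[P]\leq[b']+w,\qquad[(b-t)_+]+w\leq k[1]\leq[b]+w.
\]
Therefore
\begin{align*}
[(b'-t)_+]+k[1]&\leq[(b'-t)_+]+w+[b]\leq[P]+[b],\\
[(b-t)_+]+[P]&\leq[(b-t)_+]+w+[b']\leq k[1]+[b'].
\end{align*}
Letting $t\to0$ gives $[b']+k[1]=[b]+[P]$, as claimed.

This proves the formula for $x=[a]-r_0(a)[1]$ with $a$ admissible. By functional calculus, every positive matrix over
$A[X]^\sim$ is Cuntz equivalent to an admissible one. The general case follows by taking suprema.
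\end{proof}

\begin{proposition}\label{comparison}
Let $\sigma,\sigma'\colon A[X]\to D$ be homomorphisms whose restrictions to $A$ are approximately unitarily
equivalent. Then the morphisms $\Ct_X(A)\to\Cu^\sim(D)$ induced by $\sigma$ and $\sigma'$ are equivalent.
\end{proposition}
\begin{proof}
By Lemma \ref{aue}, there is a net $(\sigma_\lambda)$ of unitary conjugates of $\sigma$ that converges to $\sigma'$
pointwise on $I_X$. Let $D_\infty$ be the algebra of bounded nets in $D$ modulo those that tend to zero. It has stable
rank one, because it is an ideal of $(D^\sim)_\infty$, in which every element $z$ is a limit of elements $v|z|$ with
$v$ unitary. The net $(\sigma_\lambda)$ and the constant net $\sigma'$ define homomorphisms
$\bar\sigma,\bar\sigma'\colon A[X]\to D_\infty$ that agree on $I_X$.

Let $\theta\colon\Z^X\to\K_0(D_\infty)$ be given by Lemma \ref{difference}, and write $\theta(\delta_u)=[p_u]-n[1]$.
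Lift each $p_u$ to a net of projections $p_{u,\lambda}$ over $D^\sim$ with the same scalar part. Define
$\theta_\lambda\colon\Z^X\to\K_0(D)$ by $\theta_\lambda(\delta_u)=[p_{u,\lambda}]-n[1]$.

Consider $x'\ll x$ in $\Ct_X(A)$. After decreasing $x$, we may assume that $x=[a]-k[1]$ and
$x'\leq[(a-\epsilon)_+]-k[1]$, where $a$ is a matrix over $A[X]^\sim$ and $0<\epsilon<1$. Lemma \ref{difference} says
that $\bar\sigma(a)\oplus Q$ is Cuntz equivalent to $\bar\sigma'(a)\oplus Q'$. Here $Q$ and $Q'$ are the direct sums of
copies of the $p_u$ and of $1$ that give the positive and the negative terms of $\theta(\deg x)$. Form $Q_\lambda$ and
$Q'_\lambda$ in the same way from the $p_{u,\lambda}$. For all large $\lambda$ we then have
\[
(\sigma_\lambda(a)-\epsilon)_+\oplus Q_\lambda\cuntzle\sigma'(a)\oplus Q'_\lambda,\qquad
(\sigma'(a)-\epsilon)_+\oplus Q'_\lambda\cuntzle\sigma_\lambda(a)\oplus Q_\lambda.
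\]
Since $\Cu^\sim(\sigma_\lambda)=\Cu^\sim(\sigma)$, the translate of $\Cu^\sim(\sigma)$ by $\theta_\lambda$ matches
$\Cu^\sim(\sigma')$ on $(x',x)$. One $\lambda$ serves for finitely many pairs.
\end{proof}

\begin{corollary}\label{invariance}
If $\phi,\psi\colon A\to B$ are approximately unitarily equivalent, then $\Ct(\phi)\approx\Ct(\psi)$.
\end{corollary}
\begin{proof}
A test set lies in $\Ct_X(A)$ for some finite $X$. Let $Y=\phi(X)\cup\psi(X)$. Apply Proposition \ref{comparison} to
$\phi_X,\psi_X\colon A[X]\to B[Y]^\sim\otimes\M_{X_+}$, and then use Lemma \ref{degrees}.
\end{proof}

\section{Proof of the classification}\label{proof}
\subsection{Uniqueness for NCCW complexes}
The uniqueness statement holds uniformly in the codomain.

\begin{proposition}\label{uniqueness}
Let $A$ be a 1-dimensional NCCW complex, let $\cF\subseteq A$ be finite, and let $\epsilon>0$. There is a test set $\cP$
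in $\Ct(A)$ with the following property. Let $\phi,\psi\colon A\to B$ be homomorphisms, with $B$ of stable rank one. If
a translate of $\Ct(\phi)$ matches $\Ct(\psi)$ on $\cP$, then some unitary $v\in B^\sim$ satisfies
$\|v\phi(a)v^*-\psi(a)\|<\epsilon$ for all $a\in\cF$.
\end{proposition}
\begin{proof}
Let $\cF'$ and $\delta$ be given by Lemma \ref{aue} with $I=A$. Let $X$ be the set of edge unitaries. By Lemma
\ref{edges}, Theorem \ref{robert} (ii) applies to $A[X]$, $\cF'$, and $\delta$. It gives a test set $\mathcal G$ in
$\Cu^\sim(A[X])$. Every element of $\Cu^\sim(A[X])$ is the supremum of a $\ll$-increasing sequence of elements of finite
degree. So for each $(g',g)\in\mathcal G$ we can choose $x'\ll x$ in $\Ct_X(A)$ with $g'\leq x'$ and $x\leq g$ in
$\Cu^\sim(A[X])$. Let $\cP$ be the set of these pairs $(x',x)$.

Suppose that $\Ct(\phi)^\theta$ matches $\Ct(\psi)$ on $\cP$. Choose a finite $Y\supseteq\phi(X)\cup\psi(X)$ such that
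$\theta(\Z^X)\subseteq\K_0(B[Y])$. For $u\in X$, write $\theta(\delta_u)=[p_u]-[q_u]$, where $p_u$ and $q_u$ are
projections over $B[Y]^\sim$. Let $\chi_u$ be the coordinates of the quotient map $\chi$ in \eqref{extension}. For $N$
large, define homomorphisms $A[X]\to\M_N(B[Y]^\sim)$ by
\[
\sigma=\phi_X\oplus\bigoplus_{u\in X}\chi_u(\cdot)p_u,\qquad
\sigma'=\psi_X\oplus\bigoplus_{u\in X}\chi_u(\cdot)q_u.
\]
If $x\in\Ct_X(A)$ has degree $d$, then
\[
\Cu^\sim(\sigma)(x)=\Ct(\phi)(x)+\sum_ud_u[p_u],\qquad
\Cu^\sim(\sigma')(x)=\Ct(\psi)(x)+\sum_ud_u[q_u].
\]
So $\Cu^\sim(\sigma)$ and $\Cu^\sim(\sigma')$ match on $\cP$, and hence on $\mathcal G$. We obtain a unitary $w$ with
$\|w\sigma(a)w^*-\sigma'(a)\|<\delta$ for $a\in\cF'$. The characters $\chi_u$ vanish on $A$. Thus $\sigma$ and $\sigma'$
restrict on $A$ to $\phi$ and $\psi$, with values in the hereditary subalgebra $B$ of $\M_N(B[Y]^\sim)$. Lemma \ref{aue}
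now provides $v$.
\end{proof}

\subsection{Existence for NCCW complexes}
\begin{proposition}\label{existence}
Theorem \ref{main} (i) holds when $A$ is a 1-dimensional NCCW complex.
\end{proposition}
\begin{proof}
Let $X$ be the set of edge unitaries, and let $l$ be its cardinality. By Proposition \ref{basic} (ii), $\alpha$ maps
$\Ct_X(A)$ into $\Ct_Y(B)$ for some finite $Y$. Put
\[
C=A[X]^\sim,\qquad D=B[Y]^\sim,
\]
and regard $\alpha$ as a morphism $\Ct_X(A)\to\Cu^\sim(D)$. We will extend a translate of $\alpha$ to a morphism
$\Cu(C)\to\Cu(D)$, adapting the argument of \cite[Lemma 3.2.1]{robert}.

Let $W\subseteq\Cu(C)$ be the set of elements $x$ with finite rank vector $r(x)$, and put $|x|=\sum_{u\in X_+}r_u(x)$.
For an integer $N$ to be chosen, define
\[
\beta(x)=\alpha\big(x-r_0(x)[1_C]\big)+N|x|\,[1_D]\qquad(x\in W).
\]
This map is additive. On the elements with a given rank vector, it preserves the order, increasing suprema, and $\ll$.

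\emph{Step 1. For large $N$, the map $\beta$ is positive.} Put $h_0=1-\sum_{u\in X}h_u$. The vectors $r(h_u)$, for
$u\in X_+$, form the standard basis of $\Z^{X_+}$. Choose an integer $M\geq0$ such that
\[
\alpha\big([h_u]-r_0(h_u)[1_C]\big)\geq-M[1_D]\qquad\text{for all }u\in X_+.
\]
Given $x\in W$, let $h\in\M_{|x|}(C)$ be the diagonal matrix in which $h_u$ appears $r_u(x)$ times. Every positive element
of $I_X\subseteq\M_{l+1}(A)$ has Cuntz class at most $(l+1)[s_A]$. So \eqref{samerank} gives
\[
[h]\leq x+(l+1)|x|\,[s_A].
\]
Both sides have rank vector $r(x)$. Subtract $r_0(x)[1_C]$, apply $\alpha$, and use that $\alpha([s_A])\leq[b]\leq[1_D]$.
The result is
\[
-M|x|\,[1_D]\leq\alpha\big(x-r_0(x)[1_C]\big)+(l+1)|x|\,[1_D].
\]
Thus $\beta(W)\subseteq\Cu(D)$ for $N=M+l+1$. We fix this $N$.

\emph{Step 2. The map $\beta$ extends to a morphism on $\Cu(C)$.} Let $x\leq y$ in $W$, and let $x'\ll x$ satisfy
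$r(x')=r(x)$. Choose $z\in\Cu^\sim(C)$ as in Lemma \ref{inverse} and put $w=y+z$. Then $w\geq0$ and
$x'+w\leq y\leq x+w$. It follows that $w\in W$ and $r(x'+w)=r(y)$. By Step 1,
\[
\beta(x')\leq\beta(x'+w)\leq\beta(y).
\]
Taking the supremum over $x'$ gives $\beta(x)\leq\beta(y)$. If $x\ll y$ in $W$, choose $y'$ with $x\leq y'\ll y$ and
$r(y')=r(y)$. Then $\beta(x)\leq\beta(y')\ll\beta(y)$. So $\beta$ preserves the order and $\ll$ on all of $W$.

Any $x\in\Cu(C)$ is the supremum of a $\ll$-increasing sequence $(x_n)$, and such a sequence lies in $W$. Put
$\beta(x)=\sup_n\beta(x_n)$. Any two such sequences are intertwined, so this is well defined. It agrees with the previous
definition on $W$, since there $r(x_n)=r(x)$ for large $n$. The properties established on $W$ show that it is a morphism
in $\CCu$.

\emph{Step 3. Lifting.} By Lemma \ref{edges}, $C$ is a unital 1-dimensional NCCW complex with $\K_1(C)=0$. Theorem
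\ref{robert} (i) gives $\rho\colon C\to D\otimes\cK$ with $\Cu(\rho)=\beta$. Let $x=y-r_0(y)[1_C]\in\Ct_X(A)$ have degree
$d$. Since $\beta([1_C])=N(l+1)[1_D]$, we get
\begin{equation}\label{lifted}
\Cu^\sim(\rho)(x)=\beta(y)-r_0(y)\beta([1_C])=\alpha(x)+N\Big(\sum_{u\in X}d_u\Big)[1_D].
\end{equation}
So $\rho$ induces a translate of $\alpha$. In particular, $[\rho(s_A)]=\alpha([s_A])\leq[b]$. By Lemma \ref{move},
$\rho|_A$ is approximately unitarily equivalent in $D\otimes\cK$ to a homomorphism $\phi\colon A\to B$.

Enlarge $Y$, and with it $D$, so that $\phi(X)\subseteq Y$. Equation \eqref{lifted} remains valid. Proposition
\ref{comparison} applies to $\rho|_{A[X]}$ and $\phi_X$, viewed as maps into $D\otimes\cK$. It shows that
$\alpha\approx\Ct(\phi)$ as morphisms $\Ct_X(A)\to\Cu^\sim(D)$. By Lemmas \ref{degrees}, \ref{edges}, and \ref{retract},
$\alpha\approx\Ct(\phi)$ as morphisms $\Ct(A)\to\Ct(B)$.
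\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
One implication of (ii) is Corollary \ref{invariance}. For NCCW complexes, the rest of the theorem follows from
Propositions \ref{uniqueness} and \ref{existence}.

Next, let $A=\varinjlim(A_i,\iota_{i,j})$, where the $A_i$ are 1-dimensional NCCW complexes, with canonical maps
$\iota_i\colon A_i\to A$. If $\Ct(\phi)\approx\Ct(\psi)$, then $\phi\iota_i$ and $\psi\iota_i$ are approximately unitarily
equivalent for all $i$. Hence so are $\phi$ and $\psi$.

Given $\alpha$ as in (i), choose $\phi_i\colon A_i\to B$ with $\Ct(\phi_i)\approx\alpha\Ct(\iota_i)$. By uniqueness,
$\phi_{i+1}\iota_{i,i+1}$ is approximately unitarily equivalent to $\phi_i$. Conjugating the $\phi_i$ successively by
unitaries, and using that the $A_i$ are separable, we can arrange that $(\phi_j\iota_{i,j})_j$ converges pointwise for
each $i$. The limits define $\phi\colon A\to B$ such that $\phi\iota_i$ is approximately unitarily equivalent to $\phi_i$.
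By Corollary \ref{invariance} and Lemma \ref{permanence} (ii), $\Ct(\phi)\approx\alpha$.

Finally, let $A$ be stably isomorphic to such a limit. Then $A\otimes\cK$ is itself such a limit. We use the notation of
Lemma \ref{permanence} (i). For $\phi\colon A\to B$ we have
$\Ct(\phi\otimes\mathrm{id})\approx\Ct(j_B)\Ct(\phi)\kappa_A$. So if $\Ct(\phi)\approx\Ct(\psi)$, then
$\phi\otimes\mathrm{id}$ and $\psi\otimes\mathrm{id}$ are approximately unitarily equivalent. By Lemma \ref{aue}, so are
$\phi$ and $\psi$.

Given $\alpha$, the morphism $\Ct(j_B)\alpha\kappa_A$ satisfies the hypothesis of (i), because $B\otimes\cK$ is stable.
Lift it to $\Phi\colon A\otimes\cK\to B\otimes\cK$. Then $[\Phi j_A(s_A)]\leq[j_B(b)]$. By Lemma \ref{move}, $\Phi j_A$ is
approximately unitarily equivalent to $j_B\phi$ for some $\phi\colon A\to B$. Hence
$\Ct(\phi)\approx\kappa_B\Ct(\Phi)\Ct(j_A)\approx\alpha$.
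\end{proof}

\begin{corollary}\label{isomorphism}
Let $A$ and $B$ be stably isomorphic to sequential inductive limits of 1-dimensional NCCW complexes. Let
$\alpha\colon\Ct(A)\to\Ct(B)$ be invertible up to equivalence, and suppose that $\alpha([s_A])=[s_B]$ for strictly positive
elements $s_A$ and $s_B$. Then $\alpha\approx\Ct(\phi)$ for an isomorphism $\phi\colon A\to B$. In particular,
\[
A\cong B\quad\text{if and only if}\quad(\Ct(A),[s_A])\cong(\Ct(B),[s_B]).
\]
\end{corollary}
\begin{proof}
Lift $\alpha$ and an inverse of it by Theorem \ref{main} (i). By (ii), both composites of the lifts are approximately inner.
Elliott's approximate intertwining argument \cite{elliott} gives an isomorphism that is approximately unitarily equivalent
to the lift of $\alpha$.
\end{proof}

\section{Special cases}\label{special}
\subsection{Algebras with trivial $\K_1$-group}
Following \cite{robert}, we say that $\Cu^\sim$ classifies the homomorphisms from $A$ if the following holds for every $B$
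of stable rank one with a strictly positive element $s_B$. Each morphism $\alpha\colon\Cu^\sim(A)\to\Cu^\sim(B)$ with
$\alpha([s_A])\leq[s_B]$ is induced by a homomorphism, and this homomorphism is unique up to approximate unitary equivalence.

\begin{proof}[Proof of Theorem \ref{sharp}]
If $\K_1(A)=0$, then Lemma \ref{retract} applies with $X=\varnothing$. So restriction to degree zero is a bijection from the
equivalence classes of morphisms $\Ct(A)\to\Ct(B)$ onto the morphisms $\Cu^\sim(A)\to\Cu^\sim(B)$. Theorem \ref{main} then
shows that $\Cu^\sim$ classifies the homomorphisms from $A$.

Suppose that $\K_1(A)\neq0$, and put $J=A\otimes\cK$. The algebra $A$ satisfies the universal coefficient theorem
\cite{rosenberg-schochet}. So some element of $\mathrm{KK}(A,A)$ induces zero on $\K_0$ and the identity on $\K_1$. In Cuntz's
picture \cite{cuntz}, it is given by homomorphisms $\rho_0,\rho_1$ from $A$ to the multiplier algebra $\mathcal M(J)$ that agree
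modulo $J$. Without changing the class, we add to both a direct summand $1\otimes\lambda$, where
$\lambda\colon A\to\mathcal M(\cK)$ is a faithful representation of infinite multiplicity. Put
\[
B=\{(y,a)\in\mathcal M(J)\oplus A\mid y-\rho_0(a)\in J\},\qquad\sigma_i(a)=(\rho_i(a),a).
\]
Then $B$ is a split extension of $A$ by $J$. Hence it is separable, it has stable rank one, and $\K_*(J)$ embeds in $\K_*(B)$.
The maps $\sigma_0,\sigma_1\colon A\to B$ agree on $\K_0$ and differ on $\K_1$, so they are not approximately unitarily
equivalent.

Let us show that $\Cu^\sim(\sigma_0)=\Cu^\sim(\sigma_1)$. It suffices to consider $x=[a]-n[1]$ with $a\in\M_k(A^\sim)^+$. If $0$
is not an accumulation point of the spectrum of $a$, then $x\in\K_0(A)$, and the two maps agree on $x$. Otherwise, let
$\epsilon>0$ be below the non-zero eigenvalues of $\pi(a)$. Choose $f\geq0$ supported in $(0,\epsilon)$ with $c=f(a)\neq0$. Then
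$c\in\M_k(A)$. Because of the summand $1\otimes\lambda$, there is a column $y$ over $\mathcal M(J)$ with $y^*\rho_1(c)y=1$. For
$e\in J^+$ we get $e=(ye^{1/2})^*\sigma_1(c)(ye^{1/2})$. Since $J$ is stable, $[\sigma_1(c)]$ dominates every element of $\Cu(J)$.
The elements $\sigma_0((a-\epsilon)_+)$ and $\sigma_1((a-\epsilon)_+)$ agree modulo $\M_k(J)$, so
\[
[\sigma_0((a-\epsilon)_+)]\leq[\sigma_1((a-\epsilon)_+)]+[\sigma_1(c)]\leq[\sigma_1(a)].
\]
Letting $\epsilon\to0$ and using symmetry, we get $[\sigma_0(a)]=[\sigma_1(a)]$. Thus the uniqueness part of the classification
by $\Cu^\sim$ fails.
\end{proof}

\subsection{Unitaries}
Let $B$ have stable rank one. If $B$ is unital, we identify its unitary group with $\cU(B)$. The spectral counting function of
$u\in\cU(B)$ is
\[
\eta_t(u)=[(h_u-t)_+]\in\Ct(B),\qquad0\leq t<1.
\]

\begin{theorem}\label{unitaries}
Two unitaries $u,v\in\cU(B)$ are approximately unitarily equivalent if and only if for every $\epsilon\in(0,1)$ there is
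$g\in\Ct(B)^\times$ such that
\[
\eta_{t+\epsilon}(u)+g\leq\eta_t(v)\quad\text{and}\quad\eta_{t+\epsilon}(v)\leq\eta_t(u)+g
\qquad\text{for all }t\in[0,1-\epsilon).
\]
\end{theorem}
\begin{proof}
Let $A=\mathrm C_0(0,1)$, and let $X$ consist of its edge unitary $e^{2\pi it}$. By Remark \ref{functions}, $\Ct_X(A)$ consists of
the lower semicontinuous functions $f\colon[0,1]\to\Z\cup\{\infty\}$ with $f(0)=0$ and $f(1)<\infty$, and $\deg f=f(1)$. Put
$\eta_t=1_{(t,1]}$ and $\zeta_t=-1_{[t,1]}$. Then $\Ct(\omega_u)(\eta_t)=\eta_t(u)$. By Theorem \ref{main} and Lemma \ref{retract},
$u$ and $v$ are approximately unitarily equivalent if and only if $\Ct(\omega_u)\approx\Ct(\omega_v)$ on $\Ct_X(A)$.

If this holds, we obtain $g=\theta(1)$ from a translate that gives a match on the pairs
$(\eta_{(k+1)\epsilon/2},\eta_{k\epsilon/2})$, where $k\geq0$ and $(k+1)\epsilon/2<1$.

Conversely, given $\epsilon$ and $g$, put $\alpha(f)=\Ct(\omega_u)(f)+f(1)g$ and $\beta=\Ct(\omega_v)$. We have
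$\eta_s+\zeta_s\leq0\leq\eta_s+\zeta_t$ for $0<s<t<1$. Hence, for $2\epsilon<t<1$,
\[
\alpha(\zeta_{t-2\epsilon})\leq\alpha(\zeta_{t-2\epsilon})+\beta(\eta_{t-\epsilon})+\beta(\zeta_t)
\leq\alpha(\zeta_{t-2\epsilon}+\eta_{t-2\epsilon})+\beta(\zeta_t)\leq\beta(\zeta_t).
\]
The same holds with $\alpha$ and $\beta$ interchanged. Every element of $\Ct_X(A)$ is an increasing supremum of lower semicontinuous
step functions that are constant near the endpoints. These are the finite sums of functions $\eta_t$ and $\zeta_t$ with $0<t<1$. So
we need only consider pairs $f'\ll f$ where $f$ is such a sum. Form $f_\epsilon$ by replacing each $\eta_t$ in the sum with
$\eta_{t+\epsilon}$, and each $\zeta_t$ with $\zeta_{t-2\epsilon}$. Then $f_\epsilon$ increases to $f$ as $\epsilon$ decreases to $0$,
so $f'\leq f_\epsilon$ for small $\epsilon$. For such $\epsilon$, the morphisms $\alpha$ and $\beta$ match on $(f',f)$.
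\end{proof}

For AF algebras, and for other results in real rank zero, compare the next corollary with \cite{cantier-unitaries} and
\cite{an-elliott-liu}.

\begin{corollary}\label{rr0}
Let $B$ have real rank zero and stable rank one. Two unitaries $u,v\in\cU(B)$ are approximately unitarily equivalent if and only if
$\Cu^\sim(\omega_u)=\Cu^\sim(\omega_v)$ and $[u]=[v]$ in $\K_1(B)$.
\end{corollary}
\begin{proof}
Necessity is clear. For sufficiency we keep the notation of the previous proof. Since $[u]=[v]$, by \eqref{exact} some translate
$\alpha$ of $\Ct(\omega_u)$ induces the same map on degrees as $\beta=\Ct(\omega_v)$. These morphisms agree in degree zero. By Theorem
\ref{unitaries}, it suffices to match a translate of $\alpha$ with $\beta$ on finitely many pairs $(x_k',x_k)$ of degree one.

Choose $x_k'\ll x_k''\ll x_k$. By Lemma \ref{inverse} and compactness of $0$, there are $z_k'\ll z_k$ with
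$x_k''+z_k\leq0\leq x_k+z_k'$. For all $j$ and $k$, the element $x_j''+z_k$ has degree zero, and so
\begin{align*}
\beta(x_j')+\alpha(z_j')\ll\beta(x_j'')+\alpha(z_j)&\leq\beta(x_k)+\beta(x_j''+z_k)+\alpha(z_j)\\
&=\beta(x_k)+\alpha(x_j''+z_j+z_k)\leq\beta(x_k)+\alpha(z_k).
\end{align*}
These inequalities take place in $\Cu^\sim(B)$. By real rank zero, every element of $\Cu^\sim(B^\sim)$ is an increasing supremum of
elements of $\K_0(B^\sim)$, and this group has the Riesz interpolation property \cite{zhang}. Hence there is $g\in\K_0(B)$ with
\[
\beta(x_k')+\alpha(z_k')\leq g\leq\beta(x_k)+\alpha(z_k)\qquad\text{for all }k.
\]
Adding $\alpha(x_k)$ to the first inequality gives $\beta(x_k')\leq\alpha(x_k)+g$. Adding $\alpha(x_k')$ to the second gives
$\alpha(x_k')+g\leq\beta(x_k)$.
\end{proof}

\section{Simple codomains}\label{simple}
Here we relate $\Ct$ to the usual invariants. Let $B$ be unital, simple, and of stable rank one. We assume that $B$ has strict
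comparison by tracial states: for $a,b\in(B\otimes\cK)^+$, if $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$, then $a\cuntzle b$.
For $\mathcal Z$-stable $B$, statements like the one below are part of \cite{cgstw}. For related results without $\mathcal Z$-stability,
obtained by other methods, see \cite{hua-white} and \cite{elliott-li-niu}. Our purpose is to show how K-theory with coefficients and
determinants arise from translations.

\begin{theorem}\label{simplethm}
Let $A$ be unital and as in Theorem \ref{main}, and let $B$ be as above. Two unital embeddings $\phi,\psi\colon A\to B$ are approximately
unitarily equivalent if and only if
\begin{enumerate}
\item[\textit{(a)}] they agree on $\K_0(A)$ and on $\K_0(A;\Z/n)$ for all $n\geq2$,
\item[\textit{(b)}] $\tau\phi=\tau\psi$ for every tracial state $\tau$ of $B$,
\item[\textit{(c)}] for every unitary $u\in A$, the element $\psi(u)\phi(u)^*$ lies in the closure of the commutator subgroup of the
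stable unitary group of $B$.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions are clearly necessary. Assume that they hold, and put $\alpha=\Ct(\phi)$ and $\beta=\Ct(\psi)$. We show that
$\alpha\approx\beta$.

A tracial state $\tau$ of $B$ gives a bounded trace on each $B[Y]$, through the normal extension of $\tau\otimes\operatorname{Tr}$ to
$B^{**}\otimes\M_{Y_+}$. Extend it to a positive trace on $B[Y]^\sim$, still denoted by $\tau$. For $x=[a]-n[1]\in\Ct_Y(B)$, put
\[
\widehat x(\tau)=d_\tau(a)-n\tau(1)\in(-\infty,\infty].
\]
This depends neither on $Y$ nor on the extension. It is additive, order preserving, and natural. By (b),
$\widehat{\alpha(x)}=\widehat{\beta(x)}$ for all $x\in\Ct(A)$.

\emph{Step 1. If $x'\ll x$ in $\Ct(B)$, $\deg x=\deg y$, and $\widehat x<\widehat y$ pointwise, then $x'\leq y$.} Take $z$ as in Lemma
\ref{inverse}. Then $\widehat z$ is finite, $y+z\in\Cu^\sim(B)$, and $\widehat y+\widehat z>0$. By strict comparison, $y+z\geq0$. So
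$x'\leq x'+z+y\leq y$.

\emph{Step 2. Let $u\in\cU(A)$, $v=\phi(u)$, and $v'=\psi(u)$. There are invertible elements $g$ of degree $\delta_{v'}-\delta_v$ with
$\sup|\widehat g|$ arbitrarily small.} Put $Y=\{v,v'\}$. By (c) and \eqref{sixterm}, some $g=[p]-[q]\in\K_0(B[Y])$ has this degree, where
$p$ and $q$ are projections of the same size over $B[Y]^\sim$. The elements $a_0=h_v\oplus p$ and $a_1=h_{v'}\oplus q$ have the same rank
vector. As in the proof of Lemma \ref{difference}, they are joined by a piecewise smooth path $(a_s)$ of admissible elements. The elements
$e^{2\pi ia_s}-1$ are matrices over $I_Y$, hence over $B$. So $(e^{2\pi ia_s})$ is a path of unitaries over $B$ from $v\oplus1$ to
$v'\oplus1$, up to permutations of the diagonal entries. Its de la Harpe--Skandalis determinant \cite{harpe-skandalis} at $\tau$ is
\[
\tau(a_1-a_0)=\tau(\ell_{v'})-\tau(\ell_v)-\widehat g(\tau)=-\widehat g(\tau),
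\]
where we have used (b). Modulo the uniform closure of the image of $\K_0(B)$, the determinant vanishes on the closure of the commutator
subgroup \cite[Theorem 3.2]{thomsen}. So, by (c), $\widehat g$ lies in that uniform closure. It remains to subtract a suitable element of
$\K_0(B)$ from $g$.

\emph{Step 3. Choice of the translate.} Let $\cP$ be a test set in $\Ct_X(A)$, with $X$ finite, and let $Y=\phi(X)\cup\psi(X)$. Consider
\[
\gamma=\beta-\alpha\colon\K_0(A[X])\to\K_0(B[Y]).
\]
By (a), $\gamma$ vanishes on $\K_0(A)$. If $\deg x\in n\Z^X$ with $n\geq2$, then the reduction of $x$ modulo $n$ comes from
$\K_0(I_X;\Z/n)=\K_0(A;\Z/n)$. By (a) again, the reduction of $\gamma(x)$ is zero, so $\gamma(x)$ is divisible by $n$.

Choose a basis $d_1,\dots,d_m$ of $\Z^X$ and positive integers $n_1,\dots,n_k$ such that $n_1d_1,\dots,n_kd_k$ is a basis of
$\deg\K_0(A[X])$. For $i\leq k$, pick $x_i\in\K_0(A[X])$ of degree $n_id_i$, and choose $\theta(d_i)$ with $n_i\theta(d_i)=\gamma(x_i)$. Then
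$\widehat{\theta(d_i)}=0$, and $\theta(d_i)$ has degree $\psi_*d_i-\phi_*d_i$, where $\phi_*$ and $\psi_*$ are the maps on degrees. For $i>k$,
use Step 2 to choose an invertible $\theta(d_i)$ of degree $\psi_*d_i-\phi_*d_i$ with $\widehat{\theta(d_i)}$ as small as we please. Now
$\alpha^\theta$ and $\beta$ induce the same map on $\Z^X$, and they agree on $\K_0(A[X])$.

\emph{Step 4. Matching.} Let $(x',x)\in\cP$. If $x$ is invertible, then $\alpha^\theta(x)=\beta(x)$, and the two morphisms match on this pair.
Otherwise $x=[a]-n[1]$, where $0$ is an accumulation point of the spectrum of $a$. For small $\epsilon>0$, the element
$x''=[(a-\epsilon)_+]-n[1]$ has the same degree as $x$, and $x'\ll x''$. A non-zero positive function of $a$ supported in $(0,\epsilon)$ gives
a non-zero $c\in\Cu(I_X)=\Cu(A)$ with $x''+c\leq x$. Since $\phi$ is injective and $B$ is simple and unital, the function
$\widehat{\alpha(c)}=\widehat{\beta(c)}$ is bounded below by some $\kappa>0$. The number $\kappa$ does not depend on $\theta$. So we may assume
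that $|\widehat{\theta(\deg x)}|<\kappa$, simultaneously for all such pairs in $\cP$. The function
$\widehat{\alpha(x'')}=\widehat{\beta(x'')}$ is finite, and therefore
\[
\widehat{\alpha^\theta(x'')}<\widehat{\beta(x)},\qquad\widehat{\beta(x'')}<\widehat{\alpha^\theta(x)}.
\]
By Step 1, $\alpha^\theta$ matches $\beta$ on $(x',x)$. Thus $\alpha\approx\beta$, and Theorem \ref{main} (ii) applies.
\end{proof}

\end{document}
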